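# Uniform convexity determines the oracle complexity of convex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal dimension-free convergence exponent of black-box convex minimization for every family of convex bodies of unbounded dimension and every order of smoothness. If the $p$-th derivative is Lipschitz in the affine-invariant norm of the domain, the exponent is $p+(p+1)/q$. Here $q\in[2,\infty]$ is the best degree of uniform convexity of a bounded prox-function. The lower bound holds for randomized algorithms and loses no logarithmic factor. Thus the Frank–Wolfe and contracting-point rates $k^{-p}$ can be improved if and only if $q<\infty$, and offline and online Lipschitz convex optimization always have the same exponent in this setting. We also answer a question of Sridharan in the negative: the fat-shattering dimension does not control oracle complexity.

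## 1. Introduction

### Setting

Let $Q\subset\mathbb R^d$ be a convex body and let $\|\cdot\|$ be the norm with unit ball $Q-Q$. With $h(g)=\max_{x\in Q}\langle g,x\rangle$, the dual norm is $\|g\|_*=h(g)+h(-g)$.

For $s>1$, write $s=p+\nu$ with $p$ an integer and $0<\nu\le1$. The class $\mathcal F_s(Q)$ consists of the functions that are $C^p$ near $Q$, are convex on $Q$, and satisfy
$$\|D^pf(x)-D^pf(y)\|\le\|x-y\|^\nu\qquad(x,y\in Q)$$
in the operator norm of multilinear forms. The oracle returns $f(x),\dots,D^pf(x)$. For $s=p+1$, this normalizes the affine-invariant constant $\mathcal V_Q^{(p+1)}(f)$ of Doikov and Nesterov [DN], up to a factor depending on $p$. The class $\mathcal F_1(Q)$ consists of the convex 1-Lipschitz functions on $\mathbb R^d$, with a value and subgradient oracle.

Define the minimax error
$$R_s(Q,k)=\inf_{\text{algorithms}}\ \sup_{f\in\mathcal F_s(Q)}\Big(\mathbb Ef(\hat x)-\min_Qf\Big).$$
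An algorithm knows $Q$, may be randomized, makes $k\ge1$ queries in $Q$, and outputs $\hat x\in Q$. For a family $\mathcal Q$ of bodies, put $R_s(\mathcal Q,k)=\sup_{Q\in\mathcal Q}R_s(Q,k)$. The positive constants $c_s,C_s$ depend only on $s$.

### Previous results

**Upper bounds.** Contracting-point methods give $R_{p+1}(Q,k)=O(k^{-p})$ on every body [DN]. The case $p=1$ is the Frank–Wolfe method. Faster methods are known when a uniformly convex prox-function is available [NY, AGJ, CGM, ABJS]. Doikov and Nesterov left open the lower bounds for general non-Euclidean geometry.

**Lower bounds for $\ell_a$ balls.** These rates are optimal, or optimal up to logarithms, on $\ell_a$ balls. See [NY, GN] for first order, [ASS, GKNS] for higher order in Euclidean space, and [CGM] for all $a$ and all orders. The construction in [CGM] applies to general norms, and is shown to be nearly tight for $\ell_a$. For smooth functions on the cube, [GN] gives $\Omega(1/(k\log k))$. The first-order problem on an $\ell_a$ ball with regularity measured in $\ell_b$ was recently settled up to logarithms [BGMM, MG, MBGM].

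**General geometry.** For *online* optimization, uniformly convex prox-functions are necessary [SST], by way of Pisier's renorming theorem [P]. Minimizing one fixed function could be easier, because the oracle's answers must be consistent with each other. Optimality of mirror descent for this offline problem was known under additional assumptions on the space [S].

For general Lipschitz problems, there is a lower bound in terms of the fat-shattering dimension [NY, SS] and an upper bound in terms of the sequential fat-shattering dimension [BGMM]. Sridharan [S, §10.1.2, Q3] asked whether the former always gives an upper bound too. This question is left open in [BGMM].

### New results

For $q\ge2$, let $U_q(Q)$ be the infimum of $\sup\psi-\inf\psi$ over convex functions $\psi:Q\to\mathbb R$ satisfying
$$\psi\Big(\frac{x+y}2\Big)\le\frac{\psi(x)+\psi(y)}2-\|x-y\|^q.\tag{1}$$
Define
$$q(\mathcal Q)=\inf\Big\{q\ge2:\ \sup_{Q\in\mathcal Q}U_q(Q)<\infty\Big\}\in[2,\infty].$$

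**Theorem 1.** *Let $\mathcal Q$ be any family of convex bodies of unbounded dimension, let $q=q(\mathcal Q)$, and let $s\ge1$. Put $\alpha=s-1+s/q$. Then*
$$c_sk^{-\alpha}\le R_s(\mathcal Q,k)\le k^{-\alpha+o(1)}.$$
*The lower bound holds for every $k$. The upper bound is achieved deterministically. If $q=\infty$, or if the infimum defining $q$ is attained, then $R_s(\mathcal Q,k)=\Theta(k^{-\alpha})$.*

For example, let $\mathcal Q$ consist of the unit balls of the finite-dimensional subspaces of an infinite-dimensional Banach space. Then $q<\infty$ exactly when the space is superreflexive [E, P]. Superreflexivity is therefore necessary and sufficient for dimension-free Lipschitz optimization, and also for any improvement in the order of the contracting-point rates.

The next theorem concerns a single body. Put
$$W(n)=\sup\mathbb E\Big\|\sum_{j=1}^nZ_j\Big\|_*,\qquad \tau_q(Q)=\sup_{n\ge1}\frac{W(n)}{n^{1-1/q}}.$$
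The first supremum is over martingale difference sequences on finite probability spaces with $\|Z_j\|_*\le1$. We call such sequences *admissible*. The function $W$ is nondecreasing, with $W(0)=0$, $W(1)=1$ and $W(n)\le n$. Up to a factor of 2, it is the minimax regret of online linear optimization on $Q$.

**Theorem 2.** *Let $Q$ be a convex body, $s\ge1$ and $2\le q<\infty$.*

*(a) A deterministic affine-invariant method achieves $R_s(Q,k)\le C_sk^{1-s}(W(k)/k)^s$.*

*(b) If $R_s(Q,k)<c_sk^{1-s-s/q}$ for a single value of $k$, then $\tau_q(Q)\le2^{23}k^2$.*

*(c) If $q>2$ and $R_s(Q,k)\le Ak^{1-s-s/q}$ for all $k$, then $W(n)\le Cn^{1-1/q}\ln^b(en)$ for all $n$, where $C$ and $b$ depend only on $s,q,A$.*

By (a) and (b), a good guarantee at one horizon and one smoothness order implies fast rates at all horizons and all orders.

For the last results, consider a complete binary tree whose inner nodes carry labels $(g,b)$ with $\|g\|_*\le1$ and $b\in\mathbb R$. The tree is *$\varepsilon$-shattered* if for every root-to-leaf path, with signs $\xi_j$ and labels $(g_j,b_j)$, some $x\in Q$ satisfies
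$$\xi_j(\langle g_j,x\rangle-b_j)\ge\varepsilon\quad\text{for all }j.\tag{2}$$
The largest depth of such a tree is $\operatorname{sfat}_\varepsilon(Q)$. Requiring the labels to depend only on the depth gives $\operatorname{fat}_\varepsilon(Q)$.

**Theorem 3.** *In the definitions of $\mathcal F_s$, $R_s$ and $\operatorname{sfat}$, allow any norm in which $Q$ has diameter at most 1. Let $0<\varepsilon\le1$.*

*(a) If $\operatorname{sfat}_\varepsilon(Q)\ge2(k+1)^2\log_2(4/\varepsilon)$, every deterministic $k$-query algorithm has worst-case error at least $c_s\varepsilon^sk^{1-s}$.*

*(b) If $\operatorname{sfat}_\varepsilon(Q)\ge Ck^4/\varepsilon^2$, where $C$ is an absolute constant, then $R_s(Q,k)\ge c_s\varepsilon^sk^{1-s}$.*

Uniform bounds on $\operatorname{sfat}_\varepsilon$ at all scales were known to suffice for dimension-free Lipschitz optimization [RST, BGMM]. Theorem 3 shows that they are necessary.

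**Corollary 4.** *There are constants $C,c>0$ and a family $\mathcal Q$ of symmetric bodies such that $\operatorname{fat}_\varepsilon(Q)\le C/\varepsilon^2$ for all $Q\in\mathcal Q$ and $\varepsilon>0$, but $R_1(\mathcal Q,k)\ge c$ for all $k$.*

**Corollary 5.** *On $[-1,1]^d$, the minimax error is $\Theta_s(k^{1-s})$ for deterministic algorithms if $d>k$, and for randomized algorithms if $d\ge2^{46}k^4$.*

Corollary 4 answers Sridharan's question. Corollary 5 removes the logarithmic gap for the cube in [GN, CGM].

### Idea of the proof

The main new contribution is the lower bound. We cut a nearly extremal martingale into blocks and use the block sums as the slopes of a hard function. A block of length $m$ can have norm far above $\sqrt m$. By Azuma's inequality, however, its value at any point chosen beforehand is of order $\sqrt m$. Later blocks therefore do not affect earlier oracle answers, although the blocks are dependent. An entropy argument shows that many blocks are simultaneously large at one feasible point.

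Throughout, we translate $Q$ so that $0\in Q$. Then $\|x\|\le1$ on $Q$.

## 2. A smooth chain without logarithmic loss

Maxima of shifted linear functions are the classical hard instances [NY, N]. Smoothed versions appear in [GN, GKNS, CGM]. We use a nested, one-sided smoothing whose derivative bounds do not depend on the number of pieces.

**Lemma 6.** *There are convex $C^\infty$ functions $F_r:\mathbb R^r\to\mathbb R$ and constants $B_j$ independent of $r$ such that:*

1. *$u_r-2(r-1)\le F_r(u)\le\max_iu_i$;*
2. *if $u_j<u_i$ for all $j>i$, then $F_r(u)=F_i(u_1,\dots,u_i)$;*
3. *$\|D^jF_r(u)\|\le B_j$ with respect to the $\ell_\infty$ norm, for all $j\ge1$.*

*Proof.* Fix a smooth nondecreasing $\chi$ with $\chi(t)=0$ for $t\le0$ and $\chi(t)=t-\frac12$ for $t\ge1$. Let $\phi(t)=\int_0^t(1-e^{-\chi})$. Then $\phi$ is convex, vanishes on $(-\infty,0]$, and satisfies $0\le\phi'<1$ and $t-2\le\phi(t)\le\max(t,0)$. Every derivative of $\chi$ of positive order is bounded, so there are constants $A_j$ with
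$$|\phi^{(j)}|\le A_je^{-\chi}=A_j(1-\phi')\qquad(j\ge2).\tag{3}$$

Define $F_1(u_1)=u_1$ and
$$F_r(u)=u_1+\phi(H),\qquad H=F_{r-1}(u_2,\dots,u_r)-u_1.$$
The map $(a,b)\mapsto a+\phi(b-a)$ is convex and nondecreasing in $b$. It lies between $b-2$ and $\max(a,b)$, and equals $a$ when $b\le a$. Convexity and property 1 follow by induction. Under the hypothesis of property 2, $F_{r-i+1}(u_i,\dots,u_r)=u_i$ by property 1. This gives property 2.

We prove property 3 by induction on $j$. Since $DF_r=(1-\phi'(H))\,du_1+\phi'(H)DF_{r-1}$, we may take $B_1=1$. For $j\ge2$, Faà di Bruno's formula and (3) give
$$\|D^jF_r\|\le\phi'(H)\|D^jF_{r-1}\|+(1-\phi'(H))B_j,\qquad B_j:=\sum_\pi A_{|\pi|}\prod_{b\in\pi}2B_{|b|}.$$
Here $\pi$ ranges over the partitions of $\{1,\dots,j\}$ with at least two blocks, so only $B_1,\dots,B_{j-1}$ occur in the definition of $B_j$. The bound is a convex combination and $D^jF_1=0$. Induction on $r$ finishes the proof. ∎

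Lemmas 7 and 8 hold for any norm in which $Q$ has diameter at most 1.

**Lemma 7.** *Fix $s,r$ and $L,\mu>0$, and put $\eta=\mu/(6r)$. To any dual vectors $g_1,\dots,g_r$ one can associate smooth convex functions $f_1,\dots,f_r$, with $f_i$ depending only on $g_1,\dots,g_i$, such that:*

*(i) if all $\|g_i\|_*\le L$, then $f_r\in\mathcal F_s(Q)$;*

*(ii) if $\langle g_j,x\rangle\ge\langle g_i,x\rangle-2\eta$ for all $j>i$, then $f_r=f_i$ near $x$;*

*(iii) if $\langle g_r,x\rangle\le\eta$ and $\langle g_i,x^*\rangle\ge\mu$ for all $i$, then $f_r(x)-f_r(x^*)\ge c_sr^{1-s}(\mu/L)^s$.*

*Proof.* For $s>1$, the derivative $D^pF_r$ is $\nu$-Hölder with constant $H_s=\max(2B_p,B_{p+1})$. Put $H_1=1$. Define
$$u_i(x)=-\frac{\langle g_i,x\rangle}\eta-3i,\qquad \kappa=\frac{(\eta/L)^s}{H_s},\qquad f_i=\kappa F_i(u_1,\dots,u_i).$$
The chain rule gives (i). In (ii), $u_j(x)\le u_i(x)-1$ for $j>i$, so property 2 applies near $x$. In (iii), property 1 gives $f_r(x)\ge-5r\kappa$ and $f_r(x^*)\le-6r\kappa$. The difference is at least $r\kappa$. ∎

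## 3. Lower bounds from martingales

The next lemma adapts the hiding argument of [N, DG]. It allows dependent directions, and it allows the useful directions to be selected after the whole sequence has been drawn.

**Lemma 8.** *Let $r=k+1\le K$. Let $G_1,\dots,G_K$ be random dual vectors on a finite probability space such that*
$$\mathbb P\big(|\langle G_t,x\rangle|>a\mid G_1,\dots,G_{t-1}\big)\le2e^{-a^2/(2\sigma^2)}\qquad(x\in Q,\ a>0).\tag{4}$$
*Let $\mu\ge36r\sqrt K\,\sigma$. Suppose that with probability at least $2^{-11}$ there are a point $x^*\in Q$ and $r$ indices $t$ with $\|G_t\|_*\le L$ and $\langle G_t,x^*\rangle\ge\mu$. Then*
$$R_s(Q,k)\ge c_sr^{1-s}(\mu/L)^s.$$

*Proof.* For $T=\{t_1<\dots<t_r\}$, let $f_i^T$ be the functions of Lemma 7 built from $G_{t_1},\dots,G_{t_r}$. On the event in the hypothesis, choose a witnessing set $T$ and put $f=f_r^T$. Otherwise put $f=0$. This defines a finitely supported distribution on $\mathcal F_s(Q)$. By averaging over random seeds, it suffices to bound the expected error of each deterministic algorithm under this distribution.

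Fix such an algorithm, and extend it arbitrarily to all sequences of answers. Regard its output as its $r$-th point. For each *fixed* $T$, simulate the algorithm by answering its $i$-th query using $f_i^T$. Call the resulting points $x_1^T,\dots,x_r^T$.

The point $x_i^T$ depends only on $G_{t_1},\dots,G_{t_{i-1}}$. Since $\eta=\mu/(6r)\ge6\sqrt K\sigma$, inequality (4) gives
$$\mathbb P\big(|\langle G_{t_j},x_i^T\rangle|>\eta\big)\le2e^{-18K}\qquad(j\ge i).$$
Take a union bound over $T,i,j$. Except with probability at most $2^{K+1}r^2e^{-18K}\le(16e^{-18})^K\le2^{-12}$,
$$|\langle G_{t_j},x_i^T\rangle|\le\eta\quad\text{for all }T\text{ and all }j\ge i.\tag{5}$$

When (5) holds, Lemma 7(ii) and induction on $i$ show that, for every $T$, the actual run on $f_r^T$ equals the simulated run. With probability at least $2^{-12}$, both (5) and the event in the hypothesis hold. Lemma 7(iii) then bounds the error from below. ∎

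Selecting terms of a martingale with knowledge of the future destroys the martingale property. The following entropy estimate, of a kind familiar from enlargement of filtrations, bounds the effect.

**Lemma 9.** *Let $Z_1,\dots,Z_n$ be admissible. Let $J\subset\{1,\dots,n\}$ be any random set taking at most $2^K$ values. Then*
$$\mathbb E\Big\|\sum_{j\in J}Z_j\Big\|_*\le2\,\mathbb EW(|J|)+\sqrt{2nK}.$$

*Proof.* Put $b_j=\mathbb E[Z_j\mid Z_{<j},J]$. Since $\mathbb E[Z_j\mid Z_{<j}]=0$, the norm $\|b_j\|_*$ is at most the $\ell_1$ distance between these two conditional laws of $Z_j$. Pinsker's inequality and the chain rule for mutual information give
$$\sum_j\mathbb E\|b_j\|_*^2\le2\sum_j\mathrm I(Z_j;J\mid Z_{<j})\le2\,\mathrm H(J)\le2K.$$
Hence $\mathbb E\sum_j\|b_j\|_*\le\sqrt{2nK}$. Conditionally on $J$, the sequence $\big(\frac12(Z_j-b_j)\big)_{j\in J}$ is admissible. The triangle inequality finishes the proof. ∎

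**Proposition 10.** *Let $\frac12\le\beta\le1$. Suppose that $n$ satisfies*
$$W(n)\ge2^{23}k^2\sqrt n\qquad\text{and}\qquad W(j)\le(j/n)^\beta W(n)\quad(1\le j\le n).$$
*Then $R_s(Q,k)\ge c_sk^{1-s-s(1-\beta)}$.*

*Proof.* Put $w=W(n)$, $r=k+1$, $K=2^{11}r$ and $\mu=w/(12K)$. Choose an admissible sequence whose sum $S$ has $\mathbb E\|S\|_*\ge2w/3$. After negating the sequence if necessary, $\mathbb Eh(S)\ge w/3$. Let $x^*\in Q$ be a maximizer of $\langle S,\cdot\rangle$.

Since $n\ge w\ge K$, we can split $\{1,\dots,n\}$ into $K$ consecutive blocks of length at most $2n/K$. Let $G_1,\dots,G_K$ be the block sums. Azuma's inequality gives (4) with $\sigma^2=2n/K$. Since $r\le2k$, the first hypothesis gives $w\ge432Kr\sqrt{2n}$. Therefore
$$\mu\ge36r\sqrt K\,\sigma\qquad\text{and}\qquad\sqrt{2nK}\le w/8.$$

*Many blocks are large at $x^*$.* Let $I=\{t:\langle G_t,x^*\rangle\ge\mu\}$, and let $J$ be the union of the corresponding blocks. The remaining blocks contribute at most $K\mu=w/12$ to $\langle S,x^*\rangle$. We have $W(j)\le w\sqrt{j/n}$ and $|J|\le2n|I|/K$. Lemma 9 and Jensen's inequality now give
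$$\frac w4\le\mathbb E\Big\|\sum_{t\in I}G_t\Big\|_*\le2w\sqrt{\frac{2\,\mathbb E|I|}K}+\frac w8.$$
Thus $\mathbb E|I|\ge2^{-9}K$.

*Few blocks have large norm.* The second hypothesis gives $\mathbb E\|G_t\|_*\le2K^{-\beta}w$. Put $L=2^{11}K^{-\beta}w$. By Markov's inequality, $\mathbb P(\|G_t\|_*>L)\le2^{-10}$.

The set $I'=\{t\in I:\|G_t\|_*\le L\}$ therefore satisfies
$$2^{-10}K\le\mathbb E|I'|\le r+K\,\mathbb P(|I'|\ge r).$$
So $\mathbb P(|I'|\ge r)\ge2^{-11}$, and Lemma 8 applies. Finally, $\mu/L=K^{\beta-1}/(12\cdot2^{11})$ is at least an absolute constant times $k^{\beta-1}$. ∎

**Proof of Theorem 2(b).** Put $\beta=1-1/q$, and suppose that $\tau_q(Q)>2^{23}k^2$. The least $n\ge1$ with $W(n)\ge2^{23}k^2n^\beta$ satisfies both hypotheses of Proposition 10. Hence $R_s(Q,k)\ge c_sk^{1-s-s/q}$. ∎

**Proof of Theorem 2(c).** Put $\beta=1-1/q$ and $\theta=(\beta-\frac12)/4>0$. Choose $n_1=n_1(q)\ge1$ so that, for all $n>n_1$, the integer $k=\lceil(en)^\theta\rceil$ satisfies $2^{23}k^2\sqrt n\le n^\beta$. With $c_s$ from Proposition 10, choose $b>0$ so that $c_se^{sb\theta}>A$.

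Let $a(n)=W(n)/(n^\beta\ln^b(en))$. Suppose that some $n>n_1$ has $a(n)\ge a(j)$ for all $j\le n$. We have
$$\frac{\ln(ej)}{\ln(en)}=1-\frac{\ln(n/j)}{\ln(en)}\le(j/n)^{1/\ln(en)}.$$
Thus $W(j)\le(j/n)^{\beta'}W(n)$ for $j\le n$, where $\beta'=\beta+b/\ln(en)$. Taking $j=1$ gives $n^{\beta'}\le W(n)\le n$. Hence $\beta'\le1$, and Proposition 10 applies with exponent $\beta'$. It gives
$$R_s(Q,k)\ge c_sk^{1-s-s/q}\,k^{sb/\ln(en)}>Ak^{1-s-s/q},$$
a contradiction. So $a(n)\le\max_{j\le n_1}a(j)\le n_1$ for all $n$. ∎

## 4. The upper bound

We combine the contraction step of [DN], a regularized Taylor step as in [CGM], and the damping idea of [CHJJS]. The search points come from an optimal online strategy. The following lemma is standard [AABR, RST].

**Lemma 11.** *For each $n$, there is a deterministic rule choosing $v_t\in Q$ from $g_1,\dots,g_{t-1}$ such that, whenever all $\|g_t\|_*\le1$,*
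$$\sum_{t=1}^n\langle g_t,v_t-x\rangle\le2W(n)\qquad(x\in Q).$$

*Proof.* Let $P_j(G)=\sup\mathbb E\,h(-G-2\sum_{i\le j}Z_i)$, with the supremum over admissible sequences. Then $P_j(G+a)\le P_j(G)+h(-a)$. Let $\pi$ range over finitely supported laws on the dual unit ball, and write $\bar g$ for the mean of $\pi$. By the minimax theorem,
$$\begin{aligned}\min_{v\in Q}\sup_{\|g\|_*\le1}\big[\langle g,v\rangle+P_{j-1}(G+g)\big]&=\sup_\pi\big[\mathbb E_\pi P_{j-1}(G+g)-h(-\bar g)\big]\\&\le\sup_\pi\mathbb E_\pi P_{j-1}(G+g-\bar g)\le P_j(G).\end{aligned}$$
At time $t$, play a minimizer for $j=n-t+1$ and $G=\sum_{i<t}g_i$. Telescoping bounds the regret by $P_n(0)\le2W(n)$. ∎

**Proof of Theorem 2(a).** For $s=1$, feed subgradients at the points $v_t$ to this rule and output the average of the $v_t$. The error is at most $2W(k)/k$.

Now let $s>1$. Let $x^*$ minimize $f$ on $Q$, and put $f^*=f(x^*)$.

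*One step.* Given $y\in Q$, let $\Omega$ be the Taylor polynomial of $f$ of degree $p$ at $y$. Let $z$ minimize $\Omega(z)+\frac2s\|z-y\|^s$ on $Q$, and put $\rho=\|z-y\|$. First-order optimality gives a vector $\zeta$ with
$$\|\zeta\|_*=\rho^{s-1},\qquad\langle\zeta,z-y\rangle=\rho^s,\qquad\langle\nabla\Omega(z)+2\zeta,x-z\rangle\ge0\quad(x\in Q).$$
Put $g=\nabla f(z)-\nabla\Omega(z)-2\zeta$. Taylor's formula gives $\|\nabla f(z)-\nabla\Omega(z)\|_*\le\rho^{s-1}$. Hence $\|g\|_*\le3\rho^{s-1}$, and
$$f(x)\ge f(z)+\langle g,x-z\rangle\quad(x\in Q),\qquad\langle g,y-z\rangle\ge\rho^s\ge\Big(\frac{\|g\|_*}3\Big)^{s/(s-1)}.\tag{6}$$
Computing $z$ takes one query, and computing $g$ takes one more. Since $\rho\le1$, we also have $f(z)-f^*\le3$.

*One epoch.* Put $B=4^s$ and let $n\ge3B$. Suppose that we have $x_1\in Q$ and a number $E$ with
$$f(x_1)-f^*\le E,\qquad E\ge(27B)^sW(n)^sn^{1-2s}.\tag{7}$$
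We show that $3n$ queries suffice to reach error $E/B$.

Set $\gamma=3B/n$ and $\lambda=3(3E/n)^{1-1/s}$. For $t=1,\dots,n$:

1. Obtain $v_t$ from Lemma 11 and set $y_t=(1-\gamma)x_t+\gamma v_t$.
2. Compute $(z_t,g_t)$ from $y_t$ as above.
3. Put $\theta_t=\lambda/\max(\lambda,\|g_t\|_*)$ and $x_{t+1}=(1-\theta_t)x_t+\theta_tz_t$.
4. Feed $\theta_tg_t/\lambda$ to the online rule.

Return the best of $x_1,\dots,x_n$.

Let $e_t=f(x_t)-f^*$. Apply (6) at the point $(1-\gamma)x_t+\gamma x^*$ and use convexity. This gives
$$e_{t+1}\le e_t-\theta_t\gamma e_t-\theta_t\langle g_t,y_t-z_t\rangle+\gamma\langle\theta_tg_t,v_t-x^*\rangle.$$
Both subtracted terms are nonnegative. Suppose that $e_t>E/B$ for every $t\le n$. If $\theta_t=1$, the first subtracted term is at least $3E/n$. If $\theta_t<1$, the second is at least $(\lambda/3)^{s/(s-1)}=3E/n$, by (6). Summing over $t$ gives
$$0\le e_{n+1}\le E-3E+2\gamma\lambda W(n).$$
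But (7) gives $\gamma\lambda W(n)<27B\,E^{1-1/s}n^{-2+1/s}W(n)\le E$. This is a contradiction.

*Restarting.* Let $n_0=\lceil3B\rceil$ and $E(n)=\Lambda_sW(n)^sn^{1-2s}$, where $\Lambda_s=\max\{(27B)^s,3n_0^{2s-1}\}$. Then $E(n_0)\ge3$ and $E(2n)\ge E(n)/B$.

Start with one step, then run epochs of lengths $n_0,2n_0,4n_0,\dots$. For each $n=2^jn_0$, the error is at most $E(n)$ after $3n$ queries. If $k\ge3n_0$, choose such an $n$ with $k/6<n\le k/3$ and use $W(n)\le W(k)$. For smaller $k$, the first step suffices. Every operation is defined in terms of $Q$ and $f$ alone, so the method is affine-invariant. ∎

## 5. Proof of Theorem 1

We need a form of the renorming theorem of [P]; see also [SST]. We include a proof that covers nonsymmetric bodies.

**Lemma 12.** *For $2\le q<q'<\infty$,*
$$\tau_q(Q)\le2U_q(Q)^{1/q}\qquad\text{and}\qquad U_{q'}(Q)\le C_{q,q'}\,\tau_q(Q)^{q'}.$$

*Proof.* Let $\Phi_n(x)$ be the supremum of $\sum_{j=1}^n\mathbb E\|M_j-M_{j-1}\|$ over $Q$-valued martingales on finite probability spaces with $\mathbb EM_0=x$. Let $V(n)=\sup_Q\Phi_n$.

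For a martingale $(M_j)$ and a difference sequence $(Z_j)$ on the same filtration, with $S=\sum_jZ_j$,
$$\mathbb E\langle S,M_n\rangle=\sum_j\mathbb E\langle Z_j,M_j-M_{j-1}\rangle.$$
Given an admissible $(Z_j)$, let $M_n$ maximize $\langle S,\cdot\rangle$ on $Q$ and let $M_j$ be its conditional expectations. This gives $\mathbb Eh(S)\le V(n)$, so $W(n)\le2V(n)$. Conversely, given $(M_j)$, choose a norming functional $g_j$ for $M_j-M_{j-1}$ and put $Z_j=\frac12(g_j-\mathbb E_{j-1}g_j)$. This gives $V(n)\le2W(n)$.

*First inequality.* Let $\psi$ satisfy (1), and let $Y$ be a finitely valued random point of $Q$ with mean $z$. Then
$$\psi(z)\le\mathbb E\psi\Big(\frac{Y+z}2\Big)\le\frac{\mathbb E\psi(Y)+\psi(z)}2-\mathbb E\|Y-z\|^q.$$
Apply this conditionally at each step of a martingale and sum. We get $\sum_j\mathbb E\|M_j-M_{j-1}\|^q\le U_q(Q)$. Hölder's inequality gives $V(n)\le U_q(Q)^{1/q}n^{1-1/q}$.

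*Second inequality.* Each $\Phi_n$ is concave, because martingales can be mixed. Let $z=(x+y)/2$. Start at $z$, toss a fair coin, and jump to the initial value of a martingale with mean $x$ or $y$. This shows that
$$\Phi_n(z)\ge\tfrac12\Phi_{n-1}(x)+\tfrac12\Phi_{n-1}(y)+\tfrac12\|x-y\|.$$
The function $\Psi_N=\frac1N\sum_{n=1}^N\Phi_n$ is concave and takes values in $[0,V(N)]$. Since $\Phi_0=0$, it satisfies
$$\Psi_N(z)-\frac{\Psi_N(x)+\Psi_N(y)}2\ge\frac{\|x-y\|}2-\frac{V(N)}N.\tag{8}$$

Write $\tau=\tau_q(Q)\ge1$, so that $V(N)\le2\tau N^{1-1/q}$. The convex function
$$\psi=-\sum_{N=1,2,4,\dots}N^{-(q'-1)/q}\,\Psi_N$$
has range at most $C_{q,q'}\tau$. For $\delta=\|x-y\|>0$, take the least power of two $N\ge(8\tau/\delta)^q$. The right side of (8) is then at least $\delta/4$. Using concavity for the other terms of the sum,
$$\frac{\psi(x)+\psi(y)}2-\psi(z)\ge c_{q,q'}\,\tau^{1-q'}\delta^{q'}.$$
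Rescaling $\psi$ finishes the proof. ∎

**Upper bound in Theorem 1.** For every finite $q'>q$, Lemma 12 bounds $\tau_{q'}$ uniformly on $\mathcal Q$. Theorem 2(a) then gives $R_s(\mathcal Q,k)=O(k^{1-s-s/q'})$. If the infimum is attained, take $q'=q$. If $q=\infty$, use $W(k)\le k$.

**Lower bound for $q>2$.** Let $2\le q'<q$. By Lemma 12, $\tau_{q'}$ is unbounded on $\mathcal Q$. Theorem 2(b) gives $R_s(\mathcal Q,k)\ge c_sk^{1-s-s/q'}$ for every $k$. The constant does not depend on $q'$, so we may let $q'\uparrow q$.

**Lower bound for $q=2$.** Put $r=k+1$ and $K=64r$. Choose $m$ so large that $\mu:=\frac18\sqrt{m/K}\ge36r\sqrt K$. The dimensions in $\mathcal Q$ are unbounded. Dvoretzky's theorem [D] therefore gives a body $Q\in\mathcal Q$ and dual vectors $w_1,\dots,w_{Km}$ with
$$\tfrac12\|a\|_2\le\Big\|\sum_ja_jw_j\Big\|_*\le\|a\|_2\qquad(a\in\mathbb R^{Km}).$$
In particular, $\sum_j\langle w_j,x\rangle^2\le1$ on $Q$.

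Let $S=\sum_j\xi_jw_j$ with independent uniform signs $\xi_j$. Split this sum into blocks $G_1,\dots,G_K$ of length $m$. Then $\|G_t\|_*\le L:=\sqrt m$, and Hoeffding's inequality gives (4) with $\sigma=1$.

By symmetry, $h(S)\ge\sqrt{Km}/4$ with probability at least $1/2$. On this event, let $x^*$ attain $h(S)$, and put $I=\{t:\langle G_t,x^*\rangle\ge\mu\}$. Then
$$\frac{\sqrt{Km}}8\le\Big\|\sum_{t\in I}G_t\Big\|_*\le\sqrt{|I|m}.$$
So $|I|\ge r$. Lemma 8 applies with $\mu/L=1/(8\sqrt K)$ and gives $R_s(Q,k)\ge c_sk^{1-s-s/2}$. ∎

**Remark.** Lemma 7(ii) gives equality on a neighbourhood, so all our lower bounds hold for every local oracle. The lower bound in Theorem 1 also holds for $k$ rounds of $P$ parallel queries, for any fixed $P$. The union bound in Lemma 8 gains a factor $P$, which is absorbed by multiplying the thresholds $36$ and $2^{23}$ by $\sqrt{\ln(eP)}$.

## 6. Shattering dimensions and the cube

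Put $r=k+1$, and again regard the algorithm's output as its $r$-th point.

**Proof of Theorem 3(a).** Fix an $\varepsilon$-shattered tree of maximal depth. For a node $v$, let $Q_v$ be the set of points of $Q$ satisfying (2) along the path to $v$. These sets are nonempty, convex and nested. Sets belonging to distinct nodes of equal depth are at distance at least $2\varepsilon$.

Let $m=\lfloor r\log_2(4/\varepsilon)\rfloor+1$. The tree has depth at least $rm$. The adversary starts at the root. When it receives $x_i$, it puts $X_i=\operatorname{span}(x_1,\dots,x_i)$ and examines the $2^m$ nodes lying $m$ levels below its current node.

One of these nodes $v$ has $\operatorname{dist}(Q_v,X_i)\ge\varepsilon/2$. Otherwise $X_i$ would contain $2^m$ points of norm at most $1+\varepsilon/2$ at mutual distances above $\varepsilon$. Comparing volumes in $X_i$ would give $2^m\le(4/\varepsilon)^r$, which is false.

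The adversary moves to $v$. By separation, there is a $g_i$ of dual norm 1 that vanishes on $X_i$ and is at least $\varepsilon/2$ on $Q_v$. The adversary answers using $f_i$ from Lemma 7, with $L=1$ and $\mu=\varepsilon/2$.

Since $\langle g_j,x_i\rangle=0$ for $j\ge i$, all answers agree with $f_r$. Apply Lemma 7(iii) with any $x^*$ in the set of the final node. ∎

**Proof of Theorem 3(b).** Let $m=\lceil72^2r^3/\varepsilon^2\rceil$. Follow a uniformly random path of length $rm$ in a shattered tree, and let $x^*$ satisfy (2) along it. Every threshold has $|b_j|\le1$, since both signs are feasible at each node.

Split $\sum_j\xi_jg_j$ into $K=r$ consecutive blocks $G_t$ of length $m$. Then $\|G_t\|_*\le m$, inequality (4) holds with $\sigma^2=m$, and
$$\langle G_t,x^*\rangle\ge m\varepsilon+\sum_{j\in\text{block }t}\xi_jb_j.$$
By Chebyshev's inequality, all these values are at least $\mu=m\varepsilon/2$ with probability at least $1-4r/(m\varepsilon^2)\ge\frac12$. Also $\mu\ge36r^{3/2}\sqrt m$. Apply Lemma 8 with $L=m$. ∎

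**Proof of Corollary 4.** James [J2] constructed a nonreflexive Banach space $Y$ of type 2. Thus there is a constant $C_Y$ such that $\mathbb E\|\sum_{j\le m}\xi_jg_j\|\le C_Y\sqrt m$ for all $g_1,\dots,g_m$ in its unit ball.

For each nonzero finite-dimensional subspace $F\subset Y$, let $Q_F$ be half the unit ball of $F^*$. The associated dual norm is the norm of $F$. If $g_1,\dots,g_m$ are $\varepsilon$-shattered, summing (2) and averaging over signs gives $m\varepsilon\le C_Y\sqrt m$. Hence $\operatorname{fat}_\varepsilon(Q_F)\le C_Y^2/\varepsilon^2$.

By James's criterion for nonreflexivity [J1], there are $y_i\in Y$ and $x_j\in Y^*$ of norm at most 1 such that $x_j(y_i)=\frac12$ for $j\le i$ and $x_j(y_i)=0$ for $j>i$. Let $F=\operatorname{span}(y_1,\dots,y_{2^n})$. Binary search for $j\in\{1,\dots,2^n\}$, with labels $(y_i,\frac18)$ and points $\frac12x_j|_F$, shows that $\operatorname{sfat}_{1/8}(Q_F)\ge n$. Since $n$ is arbitrary, Theorem 3(b) applies for every $k$. ∎

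**Proof of Corollary 5.** The upper bound follows from Theorem 2(a). On the cube, $\|g\|_*=2\|g\|_1$. Let $\mathbf e_j$ be the coordinate vectors. The sequence $Z_j=\xi_j\mathbf e_j/2$ shows that $W(n)=n$ for $n\le d$. Proposition 10 with $\beta=1$ and $n=d$ gives the randomized lower bound.

For a deterministic algorithm, use the resisting oracle of [NY]. Given $x_i$, choose an unused coordinate $l$ maximizing $|x_i^{(l)}|$. Take $g_i=\pm\mathbf e_l$ with $\langle g_i,x_i\rangle=-|x_i^{(l)}|$, and answer using $f_i$. Then $\langle g_j,x_i\rangle\ge\langle g_i,x_i\rangle$ for $j>i$, and $\langle g_r,x_r\rangle\le0$. Lemma 7 applies with $L=2$, $\mu=1$ and $x^*=\sum_ig_i$. ∎

## 7. Scope

These results concern oracle complexity with feasible queries. The method of Section 4 uses the smoothness constant, and we do not claim that it runs in polynomial time on an arbitrary body.

Theorem 1 determines the exponent for every family of unbounded dimension. We have not shown that Theorem 2(a) is tight up to logarithms for each individual body at each horizon $k\le d$. For norms unrelated to the domain, the optimal powers of $k$ in the hypotheses of Theorem 3 remain open.

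## References

- [AABR] J. Abernethy, A. Agarwal, P. Bartlett, A. Rakhlin. A stochastic view of optimal regret through minimax duality. COLT 2009.
- [ABJS] D. Adil, B. Bullins, A. Jambulapati, A. Sidford. Convex optimization with $p$-norm oracles. Preprint, 2024.
- [AGJ] A. d'Aspremont, C. Guzmán, M. Jaggi. Optimal affine-invariant smooth minimization algorithms. SIAM J. Optim. 28 (2018).
- [ASS] Y. Arjevani, O. Shamir, R. Shiff. Oracle complexity of second-order methods for smooth convex optimization. Math. Program. 178 (2019).
- [BGMM] B. Bullins, C. Guzmán, D. Martínez-Rubio, M. Molina. The first-order oracle complexity of Lipschitz convex optimization in nondual settings. arXiv:2609.20687.
- [CGM] J. P. Contreras, C. Guzmán, D. Martínez-Rubio. Non-Euclidean high-order smooth convex optimization. arXiv:2411.08987.
- [CHJJS] Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. NeurIPS 2022.
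- [D] A. Dvoretzky. Some results on convex bodies and Banach spaces. Proc. Internat. Sympos. Linear Spaces, Jerusalem, 1961.
- [DG] J. Diakonikolas, C. Guzmán. Lower bounds for parallel and randomized convex optimization. JMLR 21 (2020).
- [DN] N. Doikov, Yu. Nesterov. Affine-invariant contracting-point methods for convex optimization. arXiv:2009.08894.
- [E] P. Enflo. Banach spaces which can be given an equivalent uniformly convex norm. Israel J. Math. 13 (1972).
- [GKNS] A. Garg, R. Kothari, P. Netrapalli, S. Sherif. Near-optimal lower bounds for convex optimization for all orders of smoothness. arXiv:2112.01118.
- [GN] C. Guzmán, A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. J. Complexity 31 (2015).
- [J1] R. C. James. Weak compactness and reflexivity. Israel J. Math. 2 (1964).
- [J2] R. C. James. Nonreflexive spaces of type 2. Israel J. Math. 30 (1978).
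- [MBGM] D. Martínez-Rubio, B. Bullins, C. Guzmán, M. Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880.
- [MG] D. Martínez-Rubio, C. Guzmán. Stable movement for nondual Lipschitz convex optimization: efficiency and nearly optimal oracle rates. arXiv:2609.20701.
- [N] A. Nemirovski. On parallel complexity of nonsmooth convex optimization. J. Complexity 10 (1994).
- [NY] A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.
- [P] G. Pisier. Martingales with values in uniformly convex spaces. Israel J. Math. 20 (1975).
- [RST] A. Rakhlin, K. Sridharan, A. Tewari. Online learning via sequential complexities. JMLR 16 (2015).
- [S] K. Sridharan. *Learning from an Optimization Viewpoint.* PhD thesis, arXiv:1204.4145.
- [SS] N. Srebro, K. Sridharan. On convex optimization, fat shattering and learning. Note, 2012.
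- [SST] N. Srebro, K. Sridharan, A. Tewari. On the universality of online mirror descent. arXiv:1107.4080.
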